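\documentclass[11pt]{article}
\usepackage{amsfonts,enumerate,amsmath}

\newtheorem{theorem}{Theorem}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}

\begin{document}

\title{Closed characteristics on generic star-shaped hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The periodic problem on star-shaped energy levels goes back to Rabinowitz \cite{Rab}, who proved that every such hypersurface in $\R^{2n}$ carries a closed characteristic. An irrational ellipsoid carries exactly $n$ prime ones. It is expected that a typical hypersurface carries infinitely many, and that no hypersurface carries fewer than $n$.

The first statement was proved for $C^\infty$-generic convex hypersurfaces by Ekeland \cite{Ek}. In 1989 Viterbo \cite{Vit} extended it to star-shaped hypersurfaces for even $n$ (see also \cite{GG}). For odd $n$ his method leaves the possibility of finitely many closed characteristics, all of them hyperbolic, and to our knowledge this case has remained open. The obstacle is easy to describe. If $2k+1\geq n$, then $k$ hyperbolic characteristics of index $1$ and $k+1$ of index $2$ satisfy all the rational equivariant Morse inequalities, and these data are stable under perturbations.

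The second statement is the multiplicity conjecture. It is known for dynamically convex hypersurfaces \cite{CGG}, and for non-degenerate ones under restrictions on the indices \cite{LZ,GK,DLLW}. For a general non-degenerate hypersurface the known lower bound is two \cite{AGKM}; see the discussion in \cite{CGG}.

Taimanov \cite{Tai} studied non-contractible closed geodesics in space forms by means of the homotopy quotient of the loop space by the circle, which he used in two ways. First, its rational Betti numbers are so regular that Bott's iteration formula for a single geodesic cannot reproduce them. Second, its finite fundamental group detects geodesics that the rational count does not see. We apply an argument of the first kind to closed characteristics, together with a computation of torsion in the cohomology of the homotopy quotient. We also use a device of \c{C}ineli, Ginzburg and G\"urel \cite{CGG,CGG2}, which goes back to Shelukhin \cite{Sh}: by the Smith inequality, a bounded filtered homology has maximal dimension on arbitrarily long intervals.

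In this article we prove that for every $n\geq 2$ a $C^\infty$-generic star-shaped hypersurface in $\R^{2n}$ carries infinitely many prime closed characteristics (Theorem 5). We also show that every non-degenerate one carries at least $\min(n,4)$ of them (Theorem 6). This settles the multiplicity conjecture for non-degenerate hypersurfaces in $\R^6$ and $\R^8$. For $n\geq 5$ it improves the known bound but does not reach $n$.

\section{The loop spaces}
\label{sec2}

Let $\Sigma\subset\C^n$, $n\geq 2$, be a smooth compact hypersurface which meets every ray from the origin once and transversally. Define $H$ by $H|_\Sigma=1$ and $H(rz)=r^2H(z)$ for $r\geq 0$. The gradient $\nabla H$ is Lipschitz. Closed characteristics are the periodic trajectories on $\Sigma$ of
$$
\dot z=i\nabla H(z),
$$
taken up to a shift of time. Each of them is an iterate $c^m$ of a prime one $c$, whose period we denote by $L_c$. A number $t>0$ is {\it regular} if it is not of the form $mL_c$.

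The hypersurface is {\it non-degenerate} if no closed characteristic, prime or iterated, has $1$ as an eigenvalue of its linearised Poincar\'e map. We assume this everywhere except in Theorem 5. The Conley--Zehnder index $\mu$ is normalised so that the shortest characteristic of an irrational ellipsoid has index $n+1$. We use Bott's iteration formula in the following form.

\vskip4mm

{\bf Theorem A} \ \cite{Bott,Long} \
{\sl For every prime $c$ there are an integer $a$ and irrational numbers $\theta_1,\dots,\theta_l$, $0\leq l\leq n-1$, such that for all $m\geq 1$
\begin{equation}
\label{bott}
\mu(c^m)=ma+\sum_{j=1}^l\bigl(2\lfloor m\theta_j\rfloor+1\bigr)=m\Delta_c+\sum_{j=1}^l\bigl(1-2\{m\theta_j\}\bigr),
\end{equation}
where $\Delta_c=a+2\sum\theta_j$ is the mean index.}

\vskip4mm

We put $\rho_c=\Delta_c/L_c$. Thus an iterate of $c$ of period $t$ has index within $n-1$ of $\rho_ct$. We call $c$ {\it alternating} if $a$ is odd. The even iterates of an alternating characteristic are {\it bad}, and all other closed characteristics are {\it good}. All good iterates of $c$ have indices of the same parity.

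We consider $C^1$-functions $f$ on Euclidean spaces $E$ with $f(rx)=r^2f(x)$ for $r\geq 0$. Such a function is {\it admissible} if the origin is its only critical point. Two elementary facts will be used.

\begin{enumerate}[(i)]
\item
Along a path of admissible functions the pairs $(E,\{f<0\})$ are isotopic, because zero is a regular value on the unit sphere. For two paths $f_\sigma\geq g_\sigma$ the resulting isomorphisms in cohomology commute with the inclusions.

\item
For $f$ on $E$ and $g$ on $E'$ the inclusion
$$
\{f+g<0\}\subset(\{f<0\}\times E')\cup(E\times\{g<0\})
$$
is a homotopy equivalence. To see this, shrink the variable on which the function is larger by a continuous factor, equal to $1$ where that function is non-positive.
\end{enumerate}

\noindent
Both hold equivariantly for functions invariant under a circle action.

Let $E_N$ be the space of loops $x(s)=\sum_{|k|\leq N}x_ke^{2\pi iks}$ in $\C^n$. The circle acts on it by shifts of $s$. Put
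$$
Q(x)=\pi\sum k|x_k|^2,\qquad A_t(x)=Q(x)-t\int_0^1H(x(s))\,ds,
$$
and let $U_N(t)=\{A_t<0\}\subset E_N$. At a critical point of $A_t$, the vector $2\pi kx_k$ is the $k$-th Fourier coefficient of $t\nabla H(x)$. So critical points of unit $L^2$-norm are bounded in $H^1$. As $N\to\infty$ they subconverge uniformly to non-zero $1$-periodic solutions of $\dot x=ti\nabla H(x)$. Hence $A_t$ is admissible if $t$ is regular and $N$ is large.

Let $R$ be a principal ideal domain in which $2$ is invertible, and let $b_N=n(2N+1)$. For regular $t$ we define
$$
h^d(t;R)=H^{d+b_N}(E_N,U_N(t);R),\qquad h^d_{S^1}(t;R)=H^{d+b_N}_{S^1}(E_N,U_N(t);R).
$$
The second group is the cohomology of the homotopy quotient. It is a module over $H^\ast(BS^1;R)=R[u]$, $\deg u=2$. For $t<t'$ there are restriction maps $h(t')\to h(t)$ and $h_{S^1}(t')\to h_{S^1}(t)$.

These objects do not depend on large $N$. Indeed, write $E_{N'}=E_N\oplus E'$. By the compactness argument above, the functions
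$$
Q(x)+Q(x')-t\int H(x+\sigma x'),\qquad 0\leq\sigma\leq 1,
$$
are admissible. It remains to apply (i), (ii) and the Thom isomorphism.

For small $t$ we may deform $H$ to $|z|^2$. Therefore $h(0+;R)$ is $R$ in degree $n$, and $h_{S^1}(0+;R)$ is the free $R[u]$-module on one generator of degree $n$.

The set $U_N(t)$ is the cone over a sublevel set of the function $Q/\int H$ on the unit sphere. We recall the Morse theory of this function \cite{CZ,Vit,Long}. Fix a regular $t'$ and let $N$ be large. Then the critical points with values in $(0,t')$ form non-degenerate circles, one for each closed characteristic $x=c^m$ of period less than $t'$, and the critical values tend to the periods as $N\to\infty$. The circle of $x$ has isotropy group $\Z_m$ and Morse index $b_N+\mu(x)-1$. Its negative bundle is orientable exactly when $x$ is good. Passing this circle gives exact sequences
\begin{equation}
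\label{seq}
\dots\to h^d(t_+)\to h^d(t_-)\to\ell^{d+1}\to h^{d+1}(t_+)\to\dots
\end{equation}
in both theories. For bad $x$ we have $\ell=\ell_{S^1}=0$, and for good $x$
\begin{equation}
\label{loc}
\ell^\ast=H^{\ast-\mu(x)}(S^1;R),\qquad \ell^\ast_{S^1}=H^{\ast-\mu(x)}(B\Z_m;R).
\end{equation}
Circles on the same level may be passed together or one at a time.

The analogue of the next theorem in symplectic homology is known (see \cite{GS,CGG}). We prove it for our spaces with the broken trajectories of Chaperon \cite{Cha} (see also \cite{The}).

\begin{theorem}
There is a constant $C$ such that, over any field, the map $h(t')\to h(t)$ vanishes for all regular $t$ and $t'\geq t+C$.
\end{theorem}

{\sc Proof.}
1) Let $S=2N+1$. For $z=(z_k)\in(\C^n)^{\Z/S}$ put $w_k=(z_k+z_{k+1})/2$ and
$$
B(z)=\sum_k\Bigl(\tfrac12\langle iz_k,z_{k+1}\rangle-g_k(w_k)\Bigr),
$$
where the $g_k$ are homogeneous of degree two. The gradient of $B$ in $z_k$ is $(e_{k-1}+e_k)/2$, where $e_k=-i(z_{k+1}-z_k)-\nabla g_k(w_k)$. Since $S$ is odd, the critical points are the solutions of
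$$
z_{k+1}-z_k=i\nabla g_k(w_k).
$$
Let $g_k=\tau_kH$, where $0\leq\tau_k\leq\mathrm{const}/S$ and $\sum\tau_k=t$ is regular. Then normalised solutions would subconverge to a non-zero $t$-periodic trajectory. So $B$ is admissible for large $S$.

Identify $z$ with the loop $x\in E_N$ for which $x(k/S)=w_k$. For $\tau_k=t/S$ we get
$$
B=\sum_{|k|\leq N}S\tan(\pi k/S)\,|x_k|^2-\frac tS\sum_kH(x(k/S)).
$$
The coefficient $S\tan(\pi k/S)$ has the sign of $k$, is at least $\pi|k|$ in modulus, and tends to $\pi k$. So the compactness argument applies to the linear homotopy between $B$ and $A_t$, and this homotopy is admissible. By (i), the map $h(t')\to h(t)$ may be computed from any two systems of weights $\tau'_k\geq\tau_k$ as above, with sums $t'$ and $t$.

2) Choose an odd $S_0$ close to $S/2$. For $0\leq k<S_0$ take $\tau_k=0$ and $\tau_k'=(t'-t)/S_0$. For the other $k$ take $\tau_k=\tau'_k=t/(S-S_0)$. Let $B_a$ be the function in which the first $S_0$ terms $g_k$ are replaced by $a|w|^2$. Put
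$$
C=4/\min_{|z|=1}H,\qquad a_1=\tan(\pi/S_0).
$$
Then $a_1|w|^2\leq\tau'_kH(w)$ for $k<S_0$. So our map factors through the map induced by $\{B_0<0\}\subset\{B_{a_1}<0\}$.

Consider the first $S_0$ summands of $B_a$ as a function of $y=(z_1,\dots,z_{S_0-1})$. Its critical points are the sequences
$$
z_k=\zeta^k\alpha+(-1)^k\beta,\qquad\zeta=(1+ia)/(1-ia),
$$
with the prescribed $z_0$ and $z_{S_0}$. Thus it is non-degenerate in $y$ unless $\zeta^{S_0}=-1$. This happens exactly once for $0<a<a_1$. The quadratic part in $y$ strictly decreases with $a$, so its index at $a_1$ is larger than at $0$.

For $a=0$ and $a=a_1$ we have $\zeta^{S_0}=1$, and then $e_0=e_{S_0-1}=i(z_0-z_{S_0})$ at the critical point. By Euler's identity the critical value in both cases is
$$
\tfrac14\langle e_0,z_0+z_{S_0}\rangle=\tfrac12\langle iz_0,z_{S_0}\rangle.
$$
Hence for these two values $B_a=G+q_a$. Here $G$ depends neither on $y$ nor on $a$, and $q_a$ is a non-degenerate quadratic form in $y$ shifted by a linear function of the other variables. Moreover $q_{a_1}\leq q_0$.

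By (ii) and the K\"unneth formula, every cohomology class relative to $\{B_{a_1}<0\}$ is the product of a class relative to $\{G<0\}$ and the Thom class relative to $\{q_{a_1}<0\}$. This Thom class restricts to zero relative to $\{q_0<0\}$, since the two indices differ. This proves Theorem 1.

\section{Homotopy quotients of the loop spaces}

We use the minimal Hirsch--Brown model of the homotopy quotient \cite{AP,Jones}. If $h(t;R)$ is a free $R$-module, then $h_{S^1}(t;R)$ is the cohomology of a complex
$$
K(t)=h(t;R)\otimes R[u]
$$
whose differential $\delta$ is $R[u]$-linear and divisible by $u$. It is obtained by the perturbation lemma from singular cochains with the differential twisted by the circle action. An inclusion induces an $R[u]$-linear chain map. Modulo $u$ this map is the restriction in ordinary cohomology, and its cone computes the relative equivariant cohomology. If the circle acts through its $p$-fold covering, then $u$ is replaced by $pu$ in the matrix of $\delta$.

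\vskip4mm

{\bf Theorem B} \ (the localisation theorem, see \cite{AP}) \
{\sl Let $(X,Y)$ have the homotopy type of a finite $S^1$-CW-pair, and let $R$ be $\F_p$ or $\Z_{(p)}$. Then the restriction
$$
H^\ast_{S^1}(X,Y;R)\to H^\ast_{S^1}(X^{\Z_p},Y^{\Z_p};R)
$$
becomes an isomorphism after $u$ is inverted.}

\vskip4mm

The $\Z_p$-fixed part of $(E_{pN},U_{pN}(pt))$ consists of the loops $x(ps)$, $x\in E_N$. It is the pair $(E_N,U_N(t))$, with the circle acting through its $p$-fold covering. Therefore, if $pt$ is regular and $h(t;R)$ is free,
\begin{equation}
\label{smith}
u^{-1}h_{S^1}(pt;R)\cong H\bigl(u^{-1}K(t),\,\delta(pu)\bigr).
\end{equation}
This isomorphism preserves the parity of degrees. For $R=\F_p$ it gives
\begin{equation}
\label{smithp}
\dim h(t;\F_p)=\mathrm{rank}_{\F_p[u]}\,h_{S^1}(pt;\F_p)\leq\dim h(pt;\F_p).
\end{equation}
Equality holds only if $\delta=0$ in $K(pt)$.

Let $M^\rho_d$ be the number of good closed characteristics $c^m$ with $\mu(c^m)=d$ and $\rho_c=\rho$.

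\begin{theorem}
Let $\Sigma$ carry finitely many prime closed characteristics. Then

1) $\Delta_c>0$ for every $c$;

2) $M^\rho_d=M^\rho_{d+2}$ for all $\rho$ and all $d\geq n$.
\end{theorem}

{\sc Proof.}
We write $O(1)$ for quantities bounded in terms of $\Sigma$ alone. By Theorem 1, $h(t)$ embeds in the relative cohomology of an interval of length at most $C+1$ which starts at $t$. Hence over any field
\begin{equation}
\label{bound}
\dim h(t)=O(1),\ \mbox{and every degree in $h(t)$ is $\rho_ct+O(1)$ for some $c$.}
\end{equation}

Fix a large $\Lambda$. Choose an odd prime $p$ so large that every interval of length $p\min L_c$ contains a subinterval of length $\Lambda+1$ which is free of multiples of the numbers $pL_c$. Let $I$ be an open interval of regular values on which $\dim h(t;\F_p)$ is maximal. If $s$ is regular, then so is $s/p$. By (\ref{smithp}) and induction on $j\geq 1$, for every regular $s\in p^jI$ the dimension of $h(s;\F_p)$ is maximal and $\delta=0$. So $h_{S^1}(s;\F_p)$ is a free $\F_p[u]$-module, with Hilbert series $P_s(q)/(1-q^2)$, where $P_s$ is the Poincar\'e polynomial of $h(s;\F_p)$.

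For large $j$ we find regular $s_1$ and $s_2=s_1+\Lambda$ in $p^jI$ such that no $c^m$ with $p\mid m$ has its period between them. For a good $x$ with period in $(s_1,s_2)$, the group $\ell_{S^1}$ is $\F_p$ in degree $\mu(x)$. The restriction maps in (\ref{seq}) then have finite-dimensional kernels. Since the modules are free, these maps are injective. Comparing Hilbert series we obtain
\begin{equation}
\label{main}
P_{s_1}(q)-P_{s_2}(q)=(1-q^2)\sum_xq^{\mu(x)-1},
\end{equation}
where $x$ runs over the good characteristics with periods in $(s_1,s_2)$.

If $j$ is large, then by (\ref{bound}) the terms which belong to different values of $\rho$ have disjoint ranges of degrees. So (\ref{main}) holds for each $\rho$ separately.

Fix $\rho$. At $q=1$ the identity says that the $\rho$-parts of $h(s_1)$ and $h(s_2)$ have the same dimension $D=O(1)$. Its derivative at $q=1$ says that twice the number of summands equals $D\rho\Lambda+O(1)$. This number grows linearly with $\Lambda$. Hence $\rho>0$, which is the first statement.

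The left side of (\ref{main}) has terms only in degrees $\rho s_1+O(1)$ and $\rho s_2+O(1)$. So $M^\rho_d=M^\rho_{d+2}$ for all $d$ in an interval of length $\rho\Lambda-O(1)$.

It remains to carry this equality to a given $d\geq n$. Let $\eta>0$. Consider the even integers $B$ for which every $c$ has an even number $m_c$ with
$$
|m_c\Delta_c-B|<\eta,\qquad\mathrm{dist}(m_c\theta_{c,j},\Z)<\eta\ \mbox{ for all $j$}.
$$
They have bounded gaps, because a linear flow on a torus returns to any neighbourhood of zero with bounded gaps. Take $J$ large and then $\eta$ small, both depending on $d$. By (\ref{bott}),
$$
\mu(c^{m_c+k})=B+\mu(c^k)\quad\mbox{for $1\leq k\leq J$}.
$$
The iterates with $k\leq 0$ have index less than $B+n$, and those with $k>J$ have index greater than $B+d+2$. Hence $M^\rho_{B+d}=M^\rho_d$ and $M^\rho_{B+d+2}=M^\rho_{d+2}$. For large $\Lambda$ we can place $B+d$ in the interval found above. Theorem 2 is proved.

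\section{The indices of a single characteristic}

Theorem 2 leads to the question of when the iterates of one characteristic fill a parity class evenly. Questions of this kind are treated in the proof of Theorem 4 of \cite{Tai} and in \cite{LLX}. As there, we examine the discontinuities of the Bott formula.

\begin{theorem}
Let $c$ be prime with $\Delta_c>0$. Assume that every large $d\equiv\mu(c)\pmod 2$ is the index of exactly $D$ good iterates of $c$. Then $D=1$, and

1) either $c$ is not alternating and $\mu(c^m)=2m$ for all $m$;

2) or $c$ is alternating and $\mu(c^m)=m$ for all odd $m$.
\end{theorem}

{\sc Proof.}
Counting iterates shows that $\Delta_c=2/D$, or $\Delta_c=1/D$ if $c$ is alternating. Let $\theta=(\theta_1,\dots,\theta_l)$. Choose a multiple $L$ of $2D$ for which the closure $G$ of $\Z L\theta$ in $\R^l/\Z^l$ is connected. Every coordinate $y_j$ is a non-trivial character of the torus $G$.

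Let $k$ run over all integers, or over the odd integers if $c$ is alternating. For $y\in G$ put
$$
\mu_y(k)=k\Delta_c+\sum_j\bigl(1-2\{y_j+k\theta_j\}\bigr).
$$
For $y=mL\theta$ with $m$ large, this is $\mu(c^{mL+k})-mL\Delta_c$, and $mL\Delta_c$ is an even integer. Such points are dense in $G$. Hence $\mu_y(k)$ is an integer and is locally constant outside the wall
$$
W_k=\{y\in G:\ y_j+k\theta_j\in\Z\ \mbox{for some $j$}\}.
$$
Moreover, for $y$ outside all walls, the sequence $\mu_y(k)$ takes each value $d\equiv\mu(c)$ exactly $D$ times. Only boundedly many $k$ matter for a given $d$.

Walls with different $k$ have no common piece of codimension one. Indeed, suppose that $y_j=-k\theta_j$ and $y_{j'}=-k'\theta_{j'}$ on such a piece. Then $\alpha y_j=\beta y_{j'}$ on $G$ for some non-zero integers $\alpha,\beta$. At the point $L\theta$ this gives $\alpha\theta_j-\beta\theta_{j'}\in\Q$, and on the piece it gives $\alpha k\theta_j-\beta k'\theta_{j'}\in\Z$. So $(k-k')\theta_j\in\Q$, and $k=k'$.

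Thus, when $y$ crosses $W_k$ at a general point, among the terms that matter only $\mu_y(k)$ can change. Since the multiplicities of the values are fixed, it does not change. Therefore $\mu_y(k)$ is constant on $G\setminus W_k$ and equals its mean value $k\Delta_c$.

For $k\geq 1$ the point $y=0$ is not on $W_k$. So $\mu(c^k)=k\Delta_c$ for all good iterates. In particular $\Delta_c$ is an integer, and it is even if $c$ is not alternating. Hence $D=1$, and Theorem 3 follows.

\section{Closed characteristics}

For convex hypersurfaces, coincidences among the numbers $\rho_c$ were found by Ekeland and Hofer \cite{EH}. The next theorem needs no condition on the indices. In its proof we compute the $p$-torsion of a homotopy quotient in two ways. The second computation is Chebyshev's count of the power of $p$ in a ratio of factorials.

\begin{theorem}
If a non-degenerate star-shaped hypersurface in $\R^{2n}$, $n\geq 2$, carries finitely many prime closed characteristics, then $\rho_c=\rho_{c'}$ for two distinct prime characteristics $c$ and $c'$.
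\end{theorem}

{\sc Proof.}
Assume that the numbers $\rho_c$ are pairwise distinct. By Theorems 2 and 3, the $j$-th good iterate $x_j$ of $c$ has index
$$
\mu(x_j)=2j-1+\varepsilon_c,
$$
where $\varepsilon_c=0$ if $c$ is alternating and $\varepsilon_c=1$ otherwise. Let $\nu_c(t)$ be the number of good iterates of $c$ with period less than $t$, and put
$$
d_c(t)=\varepsilon_c+2\nu_c(t).
$$

1) {\sl For large regular $t$, the module $h(t;\Z[1/2])$ is free, with one generator $e_c$ of degree $d_c(t)$ for each $c$.}

Over a field of characteristic different from $2$, decompose $h$ into intervals (bars). By (\ref{seq}), a bar joins two generators of the groups $\ell$, and the later one has degree greater by one. By Theorem 1 the lengths of the bars are bounded independently of the field. Since the $\rho_c$ are distinct, both ends of a bar at a large level come from the same $c$.

The iterates of $c$ give exactly one generator in each large degree, and the generators in degrees $\mu(x_j)$ and $\mu(x_j)+1$ lie on the same level. So the bars must join the generator of degree $\mu(x_j)+1$ to the generator of degree $\mu(x_{j+1})$. Thus $h(t)$ has one generator of degree $d_c(t)$ for each $c$ over all these fields. The claim follows from the universal coefficient theorem.

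From now on $t$ is so large that the degrees $d_c(t)$ are ordered as the $\rho_c$ and differ by more than two. We call a map {\it triangular} if it sends each $e_c$ to a multiple $\kappa_ce_c$ plus a combination of generators of smaller degree. Every degree-preserving $R[u]$-linear endomorphism of $K(t)$ is triangular. So is the chain map $\kappa:K(t_+)\to K(t_-)$ which corresponds to passing a good iterate $c^m$.

Modulo $u$, the map $\kappa$ is an isomorphism in the degrees $d_{c'}$ with $c'\neq c$. So these $\kappa_{c'}$ are units. The cone of $\kappa$ therefore has cohomology $R[u]/(\kappa_c)$, up to a shift. Comparing with (\ref{loc}), we get
\begin{equation}
\label{diag}
\kappa_c=mu\quad\mbox{up to a unit of $R=\Z[1/2]$}.
\end{equation}

2) {\sl The leading minor.}

Over $\Q[u]$ the complex $K(t)$ is a direct sum of free modules of rank one and of two-term complexes $e_c\mapsto u^je_{c'}$. This splitting is achieved by a triangular change of basis. The map $h_{S^1}(t;\Q)\to h_{S^1}(0+;\Q)$ has finite-dimensional kernel and cokernel. So there is exactly one summand of the first kind. Let it correspond to $c_\ast$; then $\varepsilon_{c_\ast}\equiv n\pmod 2$.

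Let $\delta_0$ be the part of $\delta$ which maps the odd generators to the even ones, and let $r$ be its rank. Let $J$ and $I$ be the sets of sources and targets of the corresponding $r$ summands. Let $J'$ and $I'$ be the sources and targets of the remaining two-term summands. The torsion of $h_{S^1}(t;\Q)$ in even and in odd degrees has dimensions
\begin{equation}
\label{len}
\lambda=\sum_{c\in J}\nu_c(t)-\sum_{c\in I}\nu_c(t)+r,\qquad
\lambda'=\sum_{c\in J'}\nu_c(t)-\sum_{c\in I'}\nu_c(t).
\end{equation}
Indeed, each summand contributes $j=(d_c+1-d_{c'})/2$.

The map $\bigwedge^r\delta_0$ has rank one. In the split basis it is $u^\lambda\,e_I\otimes e_J^\ast$, up to a non-zero constant. A triangular change of basis rescales $e_I$ and adds terms with lower indices. It also rescales $e_J^\ast$ and adds terms with higher indices. Hence, in the original basis, the $(I,J)$-minor of $\delta_0$ is a non-zero multiple of $u^\lambda$. Every other non-zero $r\times r$ minor has higher order in $u$. We call the $(I,J)$-minor the {\it leading} one.

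The same argument applies to the relation $\delta(t_+)=\kappa^{-1}\delta(t_-)\kappa$ over $\Q[u,u^{-1}]$. It shows that $r$, $I$ and $J$ do not depend on $t$, and that
\begin{equation}
\label{minor}
\mbox{passing an iterate multiplies the leading minor by}\ \ \prod_{c\in J}\kappa_c\Big/\prod_{c\in I}\kappa_c.
\end{equation}

3) {\sl We have $r>0$.}

The kernel of $h_{S^1}(t;\Q)\to h_{S^1}(0+;\Q)$ is the torsion submodule. The cokernel has dimension $(d_{c_\ast}(t)-n)/2$ and lies in degrees of the parity of $n$. Each good iterate contributes one dimension to $\ell_{S^1}$, in degree $\mu(x)$. Taking Euler characteristics in (\ref{seq}) gives
$$
(-1)^n\,\frac{d_{c_\ast}(t)-n}{2}-\lambda+\lambda'=\sum_c(-1)^{\varepsilon_c}\nu_c(t).
$$
Here $\varepsilon_c=1$ on $J\cup I'$ and $\varepsilon_c=0$ on $I\cup J'$. After we substitute (\ref{len}), all the $\nu_c(t)$ cancel, and
$$
r=(-1)^{n+1}\,\frac{n-\varepsilon_{c_\ast}}{2}.
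$$
For even $n$ this is negative, which is already a contradiction. For odd $n$ we get $r=(n-1)/2>0$.

4) {\sl We have $r=0$.}

Fix a large $t$ which is not a rational multiple of any $L_c$. For all but finitely many primes $p$, the module $h_{S^1}(t;\F_p)$ splits into cyclic summands of the same degrees and lengths as $h_{S^1}(t;\Q)$. This condition does not involve $N$. Choose such an odd $p$ with $p>t/\min L_c$. Then take $N$ large, and work over $\Z_{(p)}$.

Modulo $p$, the map $\delta_0$ at the level $t$ has rank $r$ and has a non-zero $r\times r$ minor of order $\lambda$. This can only be the leading minor. So the leading minor is $u^\lambda$ times a unit of $\Z_{(p)}$, both in $E_N$ and in $E_{pN}$.

Let $p^v$ be the order of the torsion of $u^{-1}h_{S^1}(pt;\Z_{(p)})$ in an even degree. For any complex of free $\Z_{(p)}[u,u^{-1}]$-modules which computes this cohomology, $p^v$ is the greatest common divisor of the non-zero minors of maximal size of the odd-to-even differential.

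First we use (\ref{smith}), that is, we replace $u$ by $pu$ in $K(t)$. The leading minor becomes divisible by exactly $p^\lambda$, and the other minors by higher powers. So
$$
v=\lambda.
$$

Next we use $K(pt)$, following the leading minor in $E_{pN}$ from $t$ to $pt$. All multiplicities which occur are less than $p^2$. The good iterates with multiplicity divisible by $p$ are the $c^{pm}$ for which $c^m$ is good and has period less than $t$. There are $\nu_c(t)$ of them, and their periods lie in $(t,pt)$. By (\ref{diag}) and (\ref{minor}), the exponent of $p$ in the leading minor at $pt$ is
$$
\sum_{c\in J}\nu_c(t)-\sum_{c\in I}\nu_c(t)=\lambda-r.
$$
So $v\leq\lambda-r$, and $r=0$. This contradicts 3) and proves Theorem 4.

\medskip

We identify star-shaped hypersurfaces with positive smooth functions on the unit sphere and give them the $C^\infty$-topology.

\begin{theorem}
For every $n\geq 2$, the star-shaped hypersurfaces in $\R^{2n}$ with infinitely many prime closed characteristics contain a countable intersection of open dense sets.
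\end{theorem}

{\sc Proof.}
For $T\in\{1,2,\dots\}$ let $\mathcal O_T$ consist of the hypersurfaces with two properties: all closed characteristics of period at most $T$ are non-degenerate, and no two distinct prime ones among them satisfy $\rho_c=\rho_{c'}\geq 1/T$. This set is open, since non-degenerate characteristics, their periods and their mean indices vary continuously.

Non-degenerate hypersurfaces are dense (see \cite[Appendix]{ABW}). Such a hypersurface has finitely many prime characteristics $c$ of period at most $T+1$. Multiply $H$ by a function of degree zero, close to $1$, which equals a constant $1+\eta_c$ near each of them. This keeps $\Delta_c$ and multiplies $\rho_c$ by $1+\eta_c$. For small $\eta_c$ it creates no new characteristics of period at most $T$. So $\mathcal O_T$ is dense.

Suppose that a hypersurface in $\bigcap\mathcal O_T$ has finitely many prime closed characteristics. By Theorem 2 all $\rho_c$ are positive. They are therefore pairwise distinct, which contradicts Theorem 4. Theorem 5 is proved.

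\medskip

Theorems 2 and 3 also give a bound which holds without a genericity assumption on the periods.

\begin{theorem}
Every non-degenerate star-shaped hypersurface in $\R^{2n}$, $n\geq 2$, carries at least $\min(n,4)$ prime closed characteristics.
\end{theorem}

{\sc Proof.}
We may assume that their number is finite. Mark a characteristic by $+$ if its index has the parity of $n+1$, and by $-$ otherwise. Let $r_\pm$ be the numbers of prime characteristics of each sign, and $R_\pm$ the numbers of non-alternating ones among them. Let $\mathcal N_\pm(x)$ count the good characteristics of each sign with index at most $x$. By Theorem 2 these counts are finite, and $\mathcal N_\pm$ jumps by a constant $D_\pm$ at every large degree of its parity.

By (\ref{bott}) and equidistribution, $\mu(c^m)-m\Delta_c$ has mean value zero over the good iterates. So, in computing the mean value of $\mathcal N_\pm(x)-D_\pm x/2$, we may replace $\mu(c^m)$ by $m\Delta_c$. A non-alternating $c$ then contributes $-1/2$, and an alternating one contributes $0$. Hence for large $d\equiv n+1\pmod 2$
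$$
2\mathcal N_+(d)=D_+(d+1)-R_+,\qquad 2\mathcal N_-(d)=D_-d-R_-.
$$

By (\ref{bound}) and Theorem 2, $h_{S^1}(t;\Q)$ vanishes in any given range of degrees once $t$ is large. So in that range the relative equivariant cohomology of the interval $(0,t)$ is $\Q$ in degrees $n+1,n+3,\dots$ and zero otherwise. The Morse inequalities in degrees $d$ and $d+1$ give
$$
0\leq\mathcal N_+(d)-\mathcal N_-(d)-\frac{d-n+1}{2}\leq D_-.
$$
It follows that
\begin{equation}
\label{count}
D_+=D_-+1,\qquad|R_+-R_--n|\leq D_-.
\end{equation}

If $r_-=0$, then $D_-=0$ and $R_+=n$. If $r_-=1$, then $D_-=1$ by Theorem 3. In this case $R_+\geq n-1$ by (\ref{count}), and there are at least $n$ prime characteristics. If $r_-\geq 2$, then $D_-\geq 1$ and $D_+\geq 2$. Theorem 3 then gives $r_+\geq 2$, so there are at least four. This proves Theorem 6.

\medskip

{\sc Remark.} The relations (\ref{count}) give at least $n$ prime closed characteristics whenever $D_-\leq 1$. For $n\geq 5$ we do not exclude a small number of characteristics with small mean indices and large $D_\pm$. Nor do we exclude finitely many hyperbolic characteristics if two of them have the same $\rho_c$. By Theorem 5 no such configuration persists under all small perturbations.

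\end{document}
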